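\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\hthree}{\mathbb{H}^3}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}

\title{Long geodesics, cone-manifolds and the stability of Mostow rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove a drilling theorem for geodesics of any length. On its thick part, a closed hyperbolic cone-manifold is bi-Lipschitz to the complete structure on the complement of its singular locus. The constant depends only on the thickness and on bounds for the cone angles, the length and the tube radius of the singular locus. The main estimate says that a loss of volume $\Delta$ changes the geometry only on a set of volume $O(\Delta)$, however large the manifold is. It also shows that a degree one map between closed hyperbolic 3-manifolds is homotopic to an isometry unless it loses a universal amount of volume.
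\end{abstract}

Remove a simple closed geodesic from a hyperbolic 3-manifold $M$, and give the complement its own complete hyperbolic metric $\hat M$. Bromberg \cite{Br1} showed that lengths and projective boundaries change little if the geodesic is short. Brock and Bromberg \cite{BB} turned this into a bi-Lipschitz comparison, the drilling theorem, which is a basic tool in the deformation theory of Kleinian groups. Futer, Purcell and Schleimer \cite{FPS1,FPS2} made it effective.

These results are perturbative. They are proved by integrating the estimates of Hodgson and Kerckhoff \cite{HK} along a path of cone-manifolds from $M$ to $\hat M$. For the path to exist, the geodesic has to be short or, as in \cite{Br2}, to have a tube that is very wide in terms of its length. The comparisons obtained from stability of Einstein metrics \cite{HJ} also need a small parameter.

We remove the smallness hypothesis. The geodesic may have any length, its tube may have any positive radius, and $M$ may be a cone-manifold with any cone angles. No path of cone-manifolds is used.

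The substitute for the path is volume. Gromov and Thurston \cite{Th} proved that a degree one map between closed hyperbolic manifolds of equal volume is homotopic to an isometry. We prove a stable form of this theorem. If the volumes differ by $\Delta$, then the two manifolds are almost isometric outside a set whose volume is linear in $\Delta$, with a constant that does not depend on the manifolds. The closest earlier results are those of Soma \cite{So1}, who assumes an upper bound on the volume, of Bessi\`eres, Besson, Courtois and Gallot \cite{BBCG}, who assume an upper bound on the diameter, and of Song \cite{Song}, who fixes the hyperbolic manifold.

Our main tool is the barycenter method of Besson, Courtois and Gallot \cite{BCG1,BCG2}. It was adapted to cusped manifolds in \cite{BCS} and to singular spaces in \cite{St}. We also use the straightening of simplices of Gromov and Thurston \cite{Gr,Th}.

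The paper is organized as follows.

In \S1 we state the theorems.

In \S2 we replace a cone-manifold by two negatively curved spaces, and bound the volume gained by drilling.

In \S3 we construct barycenter maps and study the points where their Jacobian is close to one.

In \S4 we prove the linear bound on the set where the geometry changes.

In \S5 we show that the holonomy across this set stays bounded.

In \S6 we use geometric limits to fill in a bi-Lipschitz map across it.

In \S7 we prove the volume gap and treat convex co-compact manifolds.

\section{Cone-manifolds and the main theorems}

All manifolds are connected and oriented. We write $U_t(S)$ for the open $t$-neighborhood of a set $S$. A map is {\em $K$-bi-Lipschitz} if it is a homeomorphism onto its image and is locally $K$-bi-Lipschitz.

Let $M$ be a closed hyperbolic cone-manifold whose singular locus $\cC$ is a link. Near a component $c$ the metric is
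$$d\rho^2+\sinh^2\!\rho\,d\theta^2+\cosh^2\!\rho\,dz^2,$$
with $\theta$ taken modulo the cone angle $\alpha_c>0$. We allow $\alpha_c=2\pi$, so a geodesic link in a smooth manifold is an example. If $L_c$ is the length of $c$, put
$$A(M)=\sum_{c}\alpha_cL_c.$$
The {\em tube radius is at least $r$} if the sets $U_r(c)$ are disjoint embedded tubes of this form. We always take $r\le1$.

The manifold $M\setminus\cC$ has a complete hyperbolic metric of finite volume (see \S2), which we call $\hat M$. The {\em thick part} $M^{\ge\epsilon}$ is the set of points outside $U_r(\cC)$ that lie on no loop of length less than $\epsilon$ which is essential in $M\setminus\cC$.

\begin{theorem}\label{drill}
Given $r,A,\epsilon>0$ there is a $K$ with the following property. If $M$ is a closed hyperbolic cone-manifold with tube radius at least $r$ and $A(M)\le A$, then there is a diffeomorphism $M\setminus\cC\to\hat M$, isotopic to the identity, that is $K$-bi-Lipschitz on $M^{\ge\epsilon}$.
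\end{theorem}

In particular, any two cone structures on the same pair $(M,\cC)$ that satisfy these bounds can be compared through $\hat M$, whether or not a deformation joins them. Most of the geometry hardly changes at all:

\begin{theorem}\label{drillvol}
Given $r,\eta>0$ there is a $C$ with the following property. If $M$ has tube radius at least $r$, then there is a $(1+\eta)$-bi-Lipschitz diffeomorphism, homotopic to the inclusion, from an open set $R\subset M\setminus\cC$ to an open set $R'\subset\hat M$ with
$$\vol(M\setminus R)+\vol(\hat M\setminus R')\le C\,A(M).$$
\end{theorem}

The same argument applies to maps that are not homotopy equivalences.

\begin{theorem}\label{stable}
Given $\eta>0$ there is a $C$ with the following property. Let $f:N\to M$ be a degree one map between closed hyperbolic 3-manifolds. Then there are open sets $R'\subset N$ and $R\subset M$, and a $(1+\eta)$-bi-Lipschitz diffeomorphism $R'\to R$ homotopic to $f|_{R'}$, with
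$$\vol U_1(N\setminus R')+\vol U_1(M\setminus R)\le C(\vol N-\vol M).$$
\end{theorem}

\begin{theorem}\label{gap}
There is a universal $\Delta_0>0$ such that a degree one map $f:N\to M$ between closed hyperbolic 3-manifolds with $\vol N-\vol M<\Delta_0$ is homotopic to an isometry.
\end{theorem}

Soma \cite{So1} proved this with a constant depending on an upper bound for $\vol N$.

Finally we return to infinite volume, the setting of \cite{Br1}. Let $\cC$ be a geodesic link in a nonelementary convex co-compact manifold $M$. In this case $\hat M$ denotes the geometrically finite structure on $M\setminus\cC$ with the same conformal boundary as $M$.

\begin{theorem}\label{infinite}
Given $r,L,\epsilon>0$ there is a $K$ with the following property. If $M$ is convex co-compact and $\cC$ has length at most $L$ and tube radius at least $r$, then there is a $K$-bi-Lipschitz embedding $M^{\ge\epsilon}\to\hat M$ homotopic to the inclusion.
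\end{theorem}

{\bf Remark.} Our constants come from compactness arguments and are not explicit. Unlike \cite{BB}, we make no claim about distortion inside the thin part.

\section{Two negatively curved models}

The letter $C$ denotes constants that depend only on $r$ and, from \S4 on, on $\eta$. Any further dependence is indicated.

\subsection{A pinched metric}

The following construction is standard; see \cite{Ko}. For $\rho<r/2$, replace $\sinh\rho$ and $\cosh\rho$ by positive functions $p,q$ on $(-\infty,r/2]$ with positive first and second derivatives. We require that they agree with $\sinh$ and $\cosh$ near $r/2$ and are multiples of $e^\rho$ near $-\infty$. They are chosen once for each $r$.

This gives a complete metric on $M\setminus\cC$, which we call $Y$. It agrees with $M$ outside $U_{r/2}(\cC)$. In the modified region the principal sectional curvatures are $-p''/p$, $-q''/q$ and $-p'q'/pq$. So $Y$ is negatively pinched, and the pinching and all derivatives of the curvature are controlled by $r$ alone. The modified region has volume at most $CA(M)$.

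It follows that $M\setminus\cC$ is irreducible, atoroidal and not Seifert fibered. Thurston's hyperbolization theorem then provides $\hat M$.

\begin{lemma}\label{volume}
$\vol\hat M\le\vol M+CA(M)$.
\end{lemma}

For smooth $M$, linear bounds of this kind are proved by Viaggi \cite{Vi}.

\medskip
{\bf Proof.} By Perelman's work (see \cite{AST}), a metric with scalar curvature at least $-6$ on a closed hyperbolic 3-manifold $Q$ has volume at least the hyperbolic volume $\vol Q$.

Let $g$ be any metric on $Q$, and let $s_-$ be the negative part of its scalar curvature. The Yamabe metric $g_1$ in its conformal class can be scaled to have scalar curvature $-6$. H\"older's inequality bounds the Yamabe constant $-6\vol(g_1)^{2/3}$ below by $-\|s_-\|_{3/2}$. Hence
$$\vol Q\le\int_Q(s_-/6)^{3/2}\,dV_g.$$

Now let $Q$ be a long Dehn filling of $Y$. The Gromov--Thurston construction \cite{BH} replaces the hyperbolic cusps of $Y$ by solid tori with universally bounded curvature and comparable volume. The integrand is then $1$ outside the modified region, and the rest of the integral is at most $CA(M)$. As the slopes tend to infinity, $\vol Q\to\vol\hat M$. \qed

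We will often use the following averaging argument.

\begin{lemma}\label{average}
Let $Q$ be $Y$ or a complete hyperbolic 3-manifold. Let $S\subset Q$ be measurable, with preimage $\tilde S$ in the universal cover.
\begin{enumerate}
\item If $\vol(\tilde S\cap B(\tilde x,t))\ge c$ for all $x\in S'$, then $\vol U_1(S')\le C(t)\vol(S)/c$. In particular $\vol U_1(S)\le C(t)\vol U_t(S)$ for every $t>0$.
\item The points of $S$ with injectivity radius at least $\epsilon$ can be covered by $C(\epsilon)\vol U_1(S)$ unit balls.
\end{enumerate}
\end{lemma}

{\bf Proof.} By Fubini,
$$\int_Q\vol(\tilde S\cap B(\tilde x,t+1))\,dx=\int_S\vol B(\tilde y,t+1)\,dy\le C(t)\vol S.$$
The first integrand is at least $c$ on $U_1(S')$, which proves (1). For (2), take a maximal $1$-separated subset. \qed

\subsection{The branched cover}

Barycenter maps need a target with curvature at most $-1$, and $Y$ does not have this property. Let $X$ be the metric completion of the universal cover of $M\setminus\cC$, with the original hyperbolic metric.

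Near a singular line, $X$ is the infinite cyclic branched cover of $\hthree$ along a geodesic, whatever the cone angle was. So $X$ is a complete CAT$(-1)$ space; see \cite{So2}. The group $\pi_1(M\setminus\cC)$ acts on $X$ with quotient $M$. It acts freely on the regular part, and each cusp subgroup preserves a singular line. When $\cC$ is empty, $X=\hthree$ and we take $r=1$.

For $z\in X$ put $\psi_z=\log\cosh d(\cdot,z)$. This function is $1$-Lipschitz. The CAT$(-1)$ inequality $(\cosh d)''\ge\cosh d$ gives
\begin{equation}\label{convex}
\psi_z''\ge1-(\psi_z')^2\ge\cosh^{-2}d(\cdot,z)
\end{equation}
along unit speed geodesics, in the sense of distributions.

Suppose $B(y_0,t)$ contains no singular point, so that it is a hyperbolic ball. Then $\nabla\psi_z$ is Lipschitz on $B(y_0,t/4)$, with a constant depending only on $t$. This is clear if $z\in B(y_0,t/2)$. Otherwise, for $y\in B(y_0,t/4)$, let $p$ be the point of $[y,z]$ at distance $t/4$ from $y$. Then $d(\cdot,p)+d(p,z)$ is a smooth upper barrier for $d(\cdot,z)$ at $y$. So $\psi_z$ is uniformly semiconcave, as well as convex.

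\section{Barycenter maps}

In this section and the next we treat two cases together. In both, $N=\hthree/\Gamma$ has finite volume and $\sigma$ is a homomorphism from $\Gamma$ onto $\pi_1(M\setminus\cC)$.
\begin{itemize}
\item[(a)] $N=\hat M$ and $\sigma$ is the identity.
\item[(b)] $N$ is closed, $\cC$ is empty, and $\sigma$ is induced by a degree one map $f:N\to M$.
\end{itemize}

Fix $o\in\hthree$, $o'\in X$ and $2<s\le2.001$. For $x\in\hthree$ and $\gamma\in\Gamma$, give the point $\sigma(\gamma)o'$ a weight proportional to $\cosh^{-s}d(x,\gamma o)$. The sum converges because $s>2$, and we normalize it to be $1$.

In case (a) we modify the weights in a union $Z$ of deep cusp neighborhoods. For a cusp subgroup $P$, choose equivariantly a point $o_P\in\hthree$ and a point $o_P'$ on the singular line preserved by $P$. Define a second probability measure by giving $\gamma o_P'$, for $\gamma\in P$, a weight proportional to $\cosh^{-s}d(x,\gamma o_P)$. In the horoball of $P$ over $Z$, use $\cos^2\vartheta$ times the first measure plus $\sin^2\vartheta$ times the second. Here $\vartheta$ is a smooth function of the depth that rises from $0$ to $\pi/2$ within distance one of $\partial Z$, and $|d\vartheta|\le2$. In case (b), $Z$ is empty.

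We now have points $z_i\in X$ and weights $w_i(x)$ with $\sum w_i=1$. Write
$$dw_i=w_i(\xi_i-\bar\xi).$$
Off $Z$ we take $\xi_i$ to be the logarithmic derivative of the unnormalized weight, so that $|\xi_i|\le s$. On $Z$ we take $\bar\xi=0$, and then $\sum w_i|\xi_i|^2$ is bounded by a universal constant. In particular $\sum|dw_i|$ is universally bounded, and it is at most $5$ off $Z$.

Define
$$\Phi_x(y)=\sum_iw_i(x)\bigl(\psi_{z_i}(y)-\psi_{z_i}(o')\bigr).$$
This function tends to infinity with $y$, and by (\ref{convex}) it is uniformly convex on bounded sets. So it has a unique minimum point $F(x)$. The difference $\Phi_x-\Phi_{x'}$ has Lipschitz constant $O(d(x,x'))$, so $F$ is locally Lipschitz. It is $\sigma$-equivariant and descends to a map $F:N\to M$.

Where $\vartheta=\pi/2$, all the weight lies on one singular line, and so does $F(x)$. The geodesic homotopy therefore joins $F$ to $f$ in case (b). In case (a) it joins $F$ to a map that identifies $\hat M$ with $M\setminus\cC$ and collapses the ends onto $\cC$, and it keeps the ends in $\cC$. In both cases $F$ has degree one.

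Let $J$ be the signed Jacobian of $F$, with $J=0$ on $F^{-1}(\cC)$. For measurable $E\subset M$ we have
\begin{equation}\label{degree}
\int_{F^{-1}(E)}J=\vol E.
\end{equation}
At a regular point $y\in X$ define the quadratic form
$$H_x(y)=\sum_iw_i(x)\,d\psi_{z_i}\otimes d\psi_{z_i}.$$
Its trace is less than $1$. The next lemma is the inequality of \cite{BCG1,BCG2}, in a form that needs no second derivatives of $\psi_z$.

\begin{lemma}\label{jacobian}
Suppose $F$ is differentiable at $x$ and $F(x)$ is regular. Then $|J(x)|$ is universally bounded. If moreover $x\notin Z$, then:
\begin{enumerate}
\item $|J(x)|\le(s/2)^3$.
\item If $J(x)\ge0.95$, then $H_x(F(x))\le\frac78I$.
\item $\|dF_x\|\le1+o(1)$ as $s\to2$ and $J(x)\to1$, uniformly in all other data.
\end{enumerate}
\end{lemma}

{\bf Proof.} Write $D=dF_x$ and $H=H_x(F(x))$, and put $G=\sum w_i\,\xi_i\otimes\xi_i$. We may assume that $D$ is invertible. Define
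$$Bv=-\sum dw_i(v)\nabla\psi_{z_i}=-\sum w_i\,\xi_i(v)\nabla\psi_{z_i}.$$
The two sums agree because $\nabla\Phi_x(F(x))=0$. By Cauchy--Schwarz,
$$|\langle Bv,u\rangle|^2\le G(v,v)H(u,u).$$

Let $x_t=\exp(tv)$. Since $\nabla\Phi_{x_t}$ vanishes at $F(x_t)$,
$$\nabla\Phi_x(F(x_t))=\sum\bigl(w_i(x)-w_i(x_t)\bigr)\nabla\psi_{z_i}(F(x_t)).$$
Pair this with the tangent to the geodesic from $F(x)$ to $F(x_t)$. Estimate the left side by integrating (\ref{convex}) along that geodesic, and let $t\to0$. We get
$$\langle(I-H)Dv,Dv\rangle\le\langle Bv,Dv\rangle.$$
A matrix with positive definite symmetric part has determinant at least that of its symmetric part. Applied to $D^TB$, this gives $|\det D|\det(I-H)\le|\det B|$. So $G$ and $H$ are definite, and
\begin{equation}\label{two}
|J|\le\frac{\sqrt{\det G\det H}}{\det(I-H)},\qquad\|D\|\le\frac{\sqrt{\|G\|\,\|H\|}}{1-\|H\|}.
\end{equation}

Let $\tau=\tr H$, and let $a,b,c$ be the eigenvalues of $H/\tau$. Put $e_2=ab+bc+ca$ and $e_3=abc$. Then
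$$\kappa=\frac{e_2}{e_3}=\frac1a+\frac1b+\frac1c\ge9,\qquad e_2^2\ge3e_3,$$
and
$$\det(I-H)\ge(1-a)(1-b)(1-c)=e_2(1-1/\kappa).$$
Therefore
\begin{equation}\label{sharp}
|J|\le\Bigl(\frac s2\Bigr)^3\cdot\sqrt{\det(3G/s^2)}\cdot\tau^{3/2}\cdot\frac{8\kappa}{9(\kappa-1)}.
\end{equation}
This is universally bounded.

Off $Z$ we have $\tr G\le s^2$, so each of the last three factors is at most $1$. This proves (1). If $J\ge0.95$, then (\ref{sharp}) gives $\kappa\le16$. So $a,b,c\ge1/16$, which proves (2). As $s\to2$ and $J\to1$, all three factors tend to $1$. Then $G\to\frac43I$ and $H\to\frac13I$, and (3) follows from (\ref{two}). \qed

A large Jacobian at a single point controls $F$ on a ball of definite size.

\begin{lemma}\label{lipschitz}
There is a $\delta\in(0,1/100)$, depending only on $r$, with the following property. Let $x\in\hthree$ lie over a point outside $U_1(Z)$. Suppose that $F$ is differentiable at $x$, that $J(x)\ge0.95$, and that $F(x)$ is at distance at least $r$ from the singular lines. Then $F$ is $80$-Lipschitz on $B(x,20\delta)$ and maps this ball into $B(F(x),r/4)$.
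\end{lemma}

{\bf Proof.} We have $H_x(F(x))\le\frac78I$. The gradients $\nabla\psi_{z_i}$ are uniformly Lipschitz on $B(F(x),r/4)$, and $\sum|dw_i|\le5$. So there is a $t\le r/4$, depending only on $r$, such that $H_{x'}(y)\le\frac{15}{16}I$ for all $x'\in B(x,t)$ and $y\in B(F(x),t)$. By (\ref{convex}), $\Phi_{x'}''\ge1/16$ along unit speed geodesics in $B(F(x),t)$.

Also $|\nabla\Phi_{x'}(F(x))|\le5\,d(x,x')$. Hence $F(x')\in B(F(x),t)$ whenever $d(x,x')<t/80$. The same two estimates, applied to a pair of such points, give the Lipschitz constant $80$. Take $\delta=t/1600$. \qed

\begin{lemma}\label{defect}
Let $\Delta>0$ with $\Delta>\vol N-\vol M$. If $s$ is close enough to $2$ and $Z$ is deep enough, then
$$\int_N|1-J|\le\Delta\qquad\mbox{and}\qquad\vol U_1(Z)\le\Delta.$$
\end{lemma}

{\bf Proof.} By (\ref{degree}), the integral equals $\vol N-\vol M+2\int(J-1)_+$. By Lemma \ref{jacobian}, the last term is at most $2((s/2)^3-1)\vol N+C\vol Z$. \qed

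The choices of $s$ and $Z$ depend on the manifolds, but none of our constants will depend on these choices.

\section{Bounding the set where the geometry changes}

\begin{prop}\label{main}
Let $\eta>0$, and suppose that $\Delta$ exceeds both $\vol N-\vol M$ and $\vol U_r(\cC)$. Then there are relatively compact open sets $R'\subset N$ and $R\subset M\setminus U_{r/2}(\cC)$, and a diffeomorphism $h:R'\to R$, with the following properties.
\begin{enumerate}
\item The map $h$ extends to $U_\delta(R')$, and the extension has a $\sigma$-equivariant lift $\tilde h$ to $X$.
\item For $x\in R'$, the restriction of $\tilde h$ to $B(\tilde x,\delta)$ is $(1+\eta)$-bi-Lipschitz and is within $\eta$ of an isometry in the $C^2$ norm.
\item $\vol U_1(N\setminus R')\le C\Delta$ and $\vol U_{\delta/4}(M\setminus R)\le C\Delta$.
\end{enumerate}
\end{prop}

{\bf Proof.} We use a small number $\eta_0$, depending only on $r$ and $\eta$. Choose $s<2+\eta_0$ and $Z$ as in Lemma \ref{defect}.

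{\em Almost isometric balls.} Let $E\subset N$ be the union of $U_1(Z)$, $F^{-1}(U_r(\cC))$, and the set where $F$ is not differentiable or $J<1-\eta_0$. By (\ref{degree}) and Lemma \ref{defect},
$$\vol F^{-1}(U_r(\cC))\le\vol U_r(\cC)+\int_N|1-J|\le2\Delta.$$
So $\vol E\le(3+1/\eta_0)\Delta$.

Let $\Omega$ be the set of $x\in N$ for which $\tilde E$ occupies a proportion less than $\eta_0$ of $B(\tilde x,10\delta)$. It is open and relatively compact. By Lemma \ref{average},
$$\vol U_1(N\setminus\Omega)\le C\Delta.$$

For $x\in\Omega$, Lemma \ref{lipschitz} shows that $F$ is $80$-Lipschitz on $B(\tilde x,10\delta)$. Its image lies in a hyperbolic ball disjoint from the preimage of $U_{r/2}(\cC)$.

We claim that $F$ is uniformly close to an isometry on $B(\tilde x,10\delta)$, with an error that tends to zero with $\eta_0$. Indeed, take a uniform limit of such maps as $\eta_0\to0$. By Lemma \ref{jacobian}(3), its derivative has norm at most $1$ almost everywhere. By weak continuity of Jacobians, its Jacobian is $1$ almost everywhere. So its derivative is a rotation almost everywhere, and it is an isometry by Liouville's theorem in the form due to Reshetnyak \cite{Re}.

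Define $\tilde h(\tilde x)$ to be the center of mass of the image under $F$ of a fixed smooth radial probability density on $B(\tilde x,\delta)$. This is equivariant, and the construction reproduces isometries. For $x\in\Omega$, the map $\tilde h$ is therefore defined on $B(\tilde x,9\delta)$, and there it is $C^2$-close to the same isometry as $F$. For small $\eta_0$ this gives (1) and (2) for any $R'\subset\Omega$.

{\em Injectivity.} Let $n(y)$ be the number of preimages of $y$ under $F$. Then $n\ge1$ almost everywhere, and
$$\int_Mn=\int_N|J|\le\vol N+\Delta\le\vol M+2\Delta.$$
Put $E_2=\{z\in N:n(F(z))\ge2\}$. Then
$$\vol E_2\le\Delta+\int_{E_2}|J|\le\Delta+2\int_M(n-1)\le5\Delta.$$

Let $S$ be the set of $x\in\Omega$ such that $h(x)=h(x')$ for some other point $x'\in\Omega$. We show that $U_{\delta/4}(S)\subset E_2$.

Since $\sigma$ is onto, we can choose lifts with $\tilde h(\tilde x)=\tilde h(\tilde x')=y$. If $z\in B(\tilde x,\delta/4)$, then $F(z)\in B(y,\delta/2)$. This ball is covered by $F(B(\tilde x',\delta))$, because $F$ is close to an isometry. So $F(z)=F(z')$ for some $z'\in B(\tilde x',\delta)$.

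Suppose that $z'=\gamma z$ with $\gamma\in\Gamma$. Then $\sigma(\gamma)$ fixes a regular point, so it is trivial. Thus $\tilde h(\gamma\tilde x)=\tilde h(\tilde x')$, and $d(\gamma\tilde x,\tilde x')<2\delta$. This forces $\gamma\tilde x=\tilde x'$, contrary to $x\ne x'$. So $z$ and $z'$ are distinct in $N$, as required.

Let $R'$ be the interior of $\Omega\setminus S$, and let $R=h(R')$. Then $h:R'\to R$ is a diffeomorphism, and Lemma \ref{average} gives the first bound in (3).

{\em The image.} If $z\notin U_\delta(N\setminus R')$, then $R$ contains the $\delta/2$-neighborhood of $F(z)$. Since $F$ is onto, $U_{\delta/4}(M\setminus R)$ lies in $F(U_\delta(N\setminus R'))$. The volume of this set is at most
$$\int_{U_\delta(N\setminus R')}|J|\le\vol U_\delta(N\setminus R')+\Delta.$$
This gives the second bound in (3). \qed

{\bf Proof of Theorem \ref{drillvol}.} By Lemma \ref{volume}, we may apply Proposition \ref{main} in case (a) with $\Delta=CA(M)$. The regular part of $X$ is the universal cover of $M\setminus\cC$, so equivariance says that $h^{-1}$ is homotopic to the inclusion. \qed

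{\bf Proof of Theorem \ref{stable}.} By the theorem of Gromov and Thurston we may assume that $\vol N>\vol M$. Apply Proposition \ref{main} in case (b) with $\Delta=2(\vol N-\vol M)$, and then Lemma \ref{average}(1). \qed

\section{Bounding the holonomy across the exceptional set}

Until \S7 we are in case (a), with $A(M)\le A$ and $\eta\le1$. We regard $R$ as a subset of $Y$. Proposition \ref{main} and Lemma \ref{average} give
\begin{equation}\label{small}
\vol U_1(Y\setminus R)+\vol U_1(\hat M\setminus R')\le CA.
\end{equation}
The lift $\tilde h$ is a bijection between the full preimages $\tilde R'\subset\hthree$ and $\tilde R\subset\tilde Y$.

So far we know nothing about a path that crosses the complement of $R$, since $F$ may have arbitrarily large derivative there. We now show that such a path is stretched by a bounded amount. The idea is that the length of the preimage of a curve is controlled by the distortion of {\em area}, and straight triangles have bounded area.

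\begin{prop}\label{proper}
After shrinking $R$ and $R'=h^{-1}(R)$ and increasing the constant in (\ref{small}), the following holds. For all $\epsilon,\ell>0$ there is a $D=D(r,\eta,A,\epsilon,\ell)$ such that
$$d(\tilde h^{-1}(x),\tilde h^{-1}(x'))\le D$$
whenever $x,x'\in\tilde R$, $d(x,x')\le\ell$, and the injectivity radius of $Y$ at $x$ is at least $\epsilon$. The same statement holds for $\tilde h$.
\end{prop}

{\bf Proof.} The two statements have the same proof. Let $Y_1,Y_2$ be $Y$ and $\hat M$ in either order, and let $g:R_2\to R_1$ be $h$ or $h^{-1}$ accordingly. We bound the stretching of $\tilde g^{-1}$.

{\em A straightened pull-back.} Define $\phi:\tilde Y_2\to\tilde Y_1$ to be $\tilde g$ on $\tilde R_2$, and to be the lift of the identity of $M\setminus\cC$ elsewhere. This map is equivariant and Borel, and it is at bounded distance from that lift.

Let $k(z,\cdot)$ be the probability density on $\tilde Y_2$ obtained by normalizing a fixed smooth function of $d(z,\cdot)$ supported in $B(z,1/100)$. Both $k$ and $d_zk$ are bounded by $C$. For a compactly supported $j$-form $\alpha$ on $\tilde Y_1$, put
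$$\cS\alpha(z)=\int\Bigl(\int_{[\phi(z_0),\dots,\phi(z_j)]}\alpha\Bigr)\,k(z,z_0)\,d_zk(z,z_1)\wedge\dots\wedge d_zk(z,z_j)\;dz_0\cdots dz_j.$$
The brackets denote the straight simplex, defined by geodesic coning.

This is the usual passage from Alexander--Spanier cochains to forms. Stokes' theorem and the identity $\int d_zk(z,z')\,dz'=0$ give $d\cS=\cS d$. The form $\cS\alpha$ has compact support: over a compact part of $Y_2$ the simplices have bounded diameter, and deep in a cusp they lie in a horoball that misses the support of $\alpha$.

The prism construction compares $\phi$ with the lift of the identity, and shows that the two induce the same map on compactly supported cohomology. Hence $\int\cS\alpha=\int\alpha$ for $3$-forms.

Straight triangles and tetrahedra in $\tilde Y_1$ have area and volume at most $C$; see \cite{Gr}. Let $Q=U_{1/100}(Y_2\setminus R_2)$, so that $\vol Q\le CA$. For $z\notin\tilde Q$, all the simplices in the definition of $\cS\alpha(z)$ lie in $B(\tilde g(z),1/25)$.

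{\em Points.} For $x\in\tilde Y_1$, let $\omega_x$ be the $3$-form of integral one defined by the analogous density on $B(x,1/100)$. Put
$$m(x)=\int_{\tilde Q}|\cS\omega_x|.$$
This function descends to $Y_1$. We have $\int_{\tilde Y_1}|\omega_x|(y)\,dx\le C$ for every $y$. By Fubini and the volume bound for tetrahedra,
$$\int_{Y_1}m(x)\,dx=\int_Q\int_{\tilde Y_1}|\cS\omega_x|(z)\,dx\,dz\le CA.$$

Let $E_1\subset Y_1$ be the set of points that either have $m\ge1/4$ or lie within $1/2$ of $Y_1\setminus R_1$. Then $\vol E_1\le CA$. For $x\notin\tilde E_1$, the form $\cS\omega_x$ has integral one and is the sum of two parts:
\begin{itemize}
\item a part on $\tilde Q$, of mass less than $1/4$;
\item a part of mass at most $C$, supported in $B(\tilde g^{-1}(x),1/5)$.
\end{itemize}

{\em Paths.} Let $x,x'\notin\tilde E_1$ be as in the statement. Choose a $2$-form $\beta$ supported in $B(x,\ell+1)$ with
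$$d\beta=\omega_{x'}-\omega_x,\qquad|\beta|\le C(\ell).$$
The injectivity radius at $x$ is at least $\epsilon$, so at most $C(\epsilon,\ell)$ translates of this ball contain any given point. Unfolding and using the area bound for triangles, we get
$$\int_{\tilde Q}|\cS\beta|\le C(\epsilon,\ell)\vol Q.$$
Off $\tilde Q$, the form $\cS\beta$ is bounded by $C(\ell)$. It is supported there in $\tilde g^{-1}(B(x,\ell+2))$, which has volume at most $C(\ell)$. Therefore
$$\|\cS\beta\|_{L^1}\le C(\epsilon,\ell)(1+A).$$

Let $p=\tilde g^{-1}(x)$ and $p'=\tilde g^{-1}(x')$. Put $T=d(p,p')$ and $u=\min(d(p,\cdot),T)$. The description of $\cS\omega_x$ and $\cS\omega_{x'}$ gives
$$\int u\,\cS\omega_x\le C+T/4,\qquad\int(T-u)\,\cS\omega_{x'}\le C+T/4.$$
Since $u$ is $1$-Lipschitz,
$$T/2-2C\le\int u\,(\cS\omega_{x'}-\cS\omega_x)=\int u\,d\cS\beta\le\|\cS\beta\|_{L^1}.$$
This bounds $T$.

{\em Shrinking.} The map $\tilde g^{-1}$ is $2$-Lipschitz on $B(x,1/2)$ for $x\notin\tilde E_1$. So the bound extends to all points within $1/10$ of the complement of $E_1$. By Lemma \ref{average}(1), the remaining points of $Y_1$ have a unit neighborhood of volume at most $CA$. Remove them from $R_1$, and remove their preimages from $R_2$. Then do the same with the roles exchanged. Since $g$ is $2$-bi-Lipschitz, Lemma \ref{average}(1) shows that (\ref{small}) persists with a larger constant. \qed

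\section{Geometric limits}

It is enough to prove Theorem \ref{drill} for small $\epsilon$. We take $\epsilon$ less than $\delta/10$ and less than the Margulis constant for the pinching of $Y$. The {\em thin part} is the set of points that lie on an essential loop of length less than $\epsilon$.

A loop this short that meets the modified region of $Y$ stays in a tube about $\cC$, where the metric is invariant under a torus. So each component $T$ of the thin part, in $Y$, in $\hat M$, or in a geometric limit of these, is a standard tube or cusp. It is foliated by radial geodesics. The displacement of an element of its abelian fundamental group depends only on the radial coordinate.

Call $T$ {\em deep} if it is a cusp or a tube of radius greater than $1$. Outside the deep components, the injectivity radius is bounded below in terms of $r$ and $\epsilon$.

Write $e=h^{-1}$. Call a point of $Y$ {\em good} if its unit ball lies in $R$, and {\em bad} otherwise.

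\begin{lemma}\label{thin}
The following holds if $\eta$ is small enough in terms of $r$ and $\epsilon$. Let $T$ be a deep component, and let $\hat T$ be the component of the thin part of $\hat M$ with the same maximal abelian subgroup.
\begin{enumerate}
\item Near a good point of $\partial T$, the map $e$ takes $\partial T$ to a surface within $1/100$ of $\partial\hat T$ and transverse to its radial geodesics. It takes $T$ to the inner side of this surface.
\item If every point of $\partial T$ is good, then $e$ can be redefined on $T$ as a diffeomorphism onto the region inside $e(\partial T)$. It remains injective and equivariant.
\end{enumerate}
The same holds with the roles of $Y$ and $\hat M$ exchanged.
\end{lemma}

{\bf Proof.} Let $x\in\partial T$ be good, and let $a$ be an element that moves $\tilde x$ by $\epsilon$. Since $T$ is deep, the gradient of the displacement function of $a$ at $\tilde x$ is radial, and its norm is at least a definite multiple of $\epsilon$.

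The map $\tilde e$ is equivariant and $C^2$-close to an isometry on $B(\tilde x,\delta/2)$. So the displacement function of $a$ on $\hthree$, pulled back by $\tilde e$, is within $O(\eta)$ of the original one in $C^1$. The injectivity radius is preserved up to a factor $1+\eta$. For $\eta$ much smaller than $\epsilon$, this proves (1).

For (2), the surface $e(\partial T)$ is embedded and transverse to the radial geodesics, so it is a graph over $\partial\hat T$. If $T$ is a tube, equivariance shows that meridian goes to meridian. So in all cases $e|_{\partial T}$ extends to a diffeomorphism from $T$ onto the inner region.

Suppose a point of $R$ maps into this region. By Proposition \ref{main}(2), it is moved by little more than $\epsilon$ by some element of $\pi_1(T)$. So it lies in $T$ or in a thin collar of $\partial T$, and by (1) it lies in $T$. Hence the new map is injective. \qed

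We fix such an $\eta$. The lemma uses only local geometry and equivariance, so it also holds in geometric limits.

\medskip
{\bf Proof of Theorem \ref{drill}.} Take any sequence $M_n$ satisfying the hypotheses, with the associated $Y_n$, $\hat M_n$, $R_n$ and $e_n$. It suffices to find a uniform $K$ along a subsequence. We pass to subsequences without comment.

Suppose first that $\vol Y_n$ is bounded. Then $Y_n$, based at thick points, converges smoothly to a pinched manifold $Y_\infty$ of finite volume. Topologically, $Y_n$ is a Dehn filling of some of the cusps of $Y_\infty$, along slopes that tend to infinity. By Thurston's Dehn surgery theorem, $\hat M_n$ converges geometrically to the complete hyperbolic structure on $Y_\infty$. This gives diffeomorphisms $Y_n\to\hat M_n$ that are uniformly bi-Lipschitz on the thick parts. By Mostow rigidity, we can compose them with isometries to make them homotopic to the identity.

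From now on assume that $\vol Y_n\to\infty$.

\medskip
{\em Step 1: the limits.} Let $Y_n^0$ be the complement of the deep components. By (\ref{small}) and Lemma \ref{average}, the bad points of $Y_n^0$ are covered by a bounded number of unit balls. Group these balls into finitely many {\em clusters}, each of bounded diameter, whose mutual distances tend to infinity.

The set $Y_n^0$ is connected, and its volume tends to infinity. So within a bounded distance of each cluster there is a good point $y_n\in Y_n^0$. Fix one cluster, and take smooth geometric limits
$$(Y_n,y_n)\to Y_\infty,\qquad(\hat M_n,e_n(y_n))\to\hat M_\infty.$$

By Proposition \ref{proper}, a sequence of group elements has bounded displacement at $\tilde y_n$ if and only if it has bounded displacement at $\tilde e_n(\tilde y_n)$. So the identifications $\pi_1(Y_n)=\pi_1(\hat M_n)$ converge to an isomorphism
$$\varphi:\pi_1(Y_\infty)\to\pi_1(\hat M_\infty).$$

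By the same proposition and Proposition \ref{main}(2), the maps $e_n$ converge in $C^1$ to a diffeomorphism $e$ between open subsets of the limits, with a $\varphi$-equivariant lift. Both $e$ and $e^{-1}$ take bounded sets to bounded sets. The complements of the domain and range of $e$ have unit neighborhoods of finite volume. So in both limits, the bad points outside the deep components form a bounded set.

\medskip
{\em Step 2: matching the thin parts.} The isomorphism $\varphi$ takes cusp subgroups to cusp subgroups. This is clear in rank two. The boundary of a rank one cusp is an infinite annulus, which is good outside a compact set. By Lemma \ref{thin}, its good part goes to an unbounded set near the boundary of a single thin component. That component must be a rank one cusp. By symmetry, the cusps of the two limits correspond bijectively.

Let $V$ be $Y_\infty$ with the cusps of its thin part removed. Remove the cusps of $\hat M_\infty$ along surfaces that are radial graphs over the horospherical boundaries and that agree with $e(\partial V)$ outside a compact set. Call the result $\hat V$. Both $V$ and $\hat V$ are irreducible and aspherical, with incompressible boundary.

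Only finitely many deep tubes of $V$ have a bad boundary point. Redefine $e$ on all the others by Lemma \ref{thin}(2). We obtain a proper embedding
$$e:V\setminus V_0\to\hat V,$$
for some relatively compact open set $V_0$, which takes $\partial V$ to $\partial\hat V$.

The complement of the image has compact frontier, and its part outside the deep tubes is bounded. A tube that meets this complement either meets the frontier or has its boundary in that bounded part. So only finitely many tubes meet it, and it is relatively compact. Thus $e$ is a diffeomorphism between complements of compact sets, and it is still $\varphi$-equivariant.

\medskip
{\em Step 3: a diffeomorphism in the limit.} Enlarge $V_0$ so that it meets each component of $\partial V$ in the empty set, a whole torus, or an essential annulus. Since $\varphi$ matches the cusp subgroups, $e$ extends to a $\varphi$-equivariant diffeomorphism $\partial V\to\partial\hat V$. By asphericity it then extends to a map $\Psi:V\to\hat V$ inducing $\varphi$. In the same way, $e^{-1}$ and the inverse of this boundary diffeomorphism extend to a map $\Psi':\hat V\to V$.

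Choose a large compact connected submanifold $W\subset V$ containing $V_0$, and put $\hat W=\hat V\setminus e(V\setminus W)$. We require that:
\begin{itemize}
\item $\Psi(W)\subset\hat W$ and $\Psi'(\hat W)\subset W$;
\item $W$ contains every tube of the thin part that it meets, and the frontier of $W$ is good;
\item no component of $V\setminus W$ is relatively compact.
\end{itemize}
The first condition holds for all large $W$, because $\Psi$ and $\Psi'$ are inverse diffeomorphisms outside compact sets. The last condition makes $W$ and $\hat W$ irreducible.

The map $\Psi'\Psi:W\to W$ is the identity on $\partial W$. So it has degree one and is surjective on $\pi_1(W)$. This group is finitely generated and residually finite \cite{He2}, hence Hopfian, so the map is an isomorphism on $\pi_1(W)$. The same applies to $\Psi\Psi'$.

Therefore $\Psi:W\to\hat W$ is a homotopy equivalence of compact irreducible 3-manifolds that restricts to a homeomorphism of the boundaries. By Waldhausen's theorem (\cite{Wa}, \cite[Theorem 13.6]{He1}), it is homotopic rel boundary to a homeomorphism. We may take this to be a diffeomorphism
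$$g:W\to\hat W$$
that equals $e$ near the frontier of $W$. Since $W$ is compact, $g$ is bi-Lipschitz.

\medskip
{\em Step 4: returning to the sequence.} Carry out Steps 1--3 for each cluster. For large $n$, the approximating diffeomorphisms give disjoint copies $W_n\subset Y_n$ of the finitely many manifolds $W$. We may assume that they take $W\cap\partial V$ into the boundary of the thin part. They also give uniformly bi-Lipschitz maps $g_n:W_n\to\hat M_n$. Near the frontier of $W_n$, the maps $g_n$ and $e_n$ are $C^1$-close, so a small isotopy makes them agree.

Let $V_n$ be the union of $Y_n^0$ and the sets $W_n$. Every point of $V_n$ outside the sets $W_n$ is good. Define $f_n:V_n\to\hat M_n$ to be $g_n$ on each $W_n$ and $e_n$ elsewhere. This map is equivariant and is locally bi-Lipschitz, with a uniform constant.

It is also injective. The maps $e_n$ and $g_n$ are injective. By Proposition \ref{proper}, the images of different clusters are far apart. For the same reason, a point that $e_n$ maps into $g_n(W_n)$ stays at bounded distance from that cluster, and so it lies in $W_n$ by the definition of $\hat W$.

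Each boundary torus of $V_n$ bounds a deep component $T$. By Lemma \ref{thin} and the choice of $\hat V$, its image is a radial graph over the boundary of the corresponding component $\hat T$. Equivariance matches cusps with cusps and meridians with meridians. So $f_n$ extends to a diffeomorphism $Y_n\to\hat M_n$ that is homotopic to the identity.

In both the bounded and the unbounded case, the diffeomorphisms are isotopic to the identity by \cite{Wa}. On $M_n^{\ge\epsilon}$ the metrics of $Y_n$ and $M_n$ agree, so the proof is complete. \qed

{\bf Remark.} If $A(M)$ is small in terms of $r$, $\eta$ and $\epsilon$, then (\ref{small}) forces $R$ to contain the whole $\epsilon$-thick part of $Y$. Thus \S\S2--4 alone give a new proof of the drilling theorem of \cite{BB} on thick parts of closed manifolds, for all cone angles.

\section{Applications to Kleinian groups}

We first prove the volume gap.

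\medskip
{\bf Proof of Theorem \ref{gap}.} Apply Proposition \ref{main} in case (b), with $\eta=1/100$ and $\Delta=\Delta_0$. Fix $\epsilon<\delta$ less than the Margulis constant. If $\Delta_0$ is small enough, then Lemma \ref{average}(2) shows that $N\setminus R'$ lies in the deep tubes of the $\epsilon$-thin part.

Let $N^0\subset R'$ be the complement of these tubes. Then $h$ embeds $N^0$ in $M$, and $h_*:\pi_1(N^0)\to\pi_1(M)$ is onto.

Let $T$ be one of the tubes. Some element of $\pi_1(\partial T)$ moves a lift of a point of $\partial T$ by $\epsilon$. Since $\tilde h$ is equivariant and is injective on balls of radius $\delta$, this element has nontrivial image in $\pi_1(M)$. So the torus $h(\partial T)$ does not lie in a ball. As $M$ is irreducible and atoroidal, the torus bounds a solid torus $T'$.

The solid torus $T'$ cannot contain $h(N^0)$, because $\pi_1(M)$ is not cyclic. Hence $M$ is the union of $h(N^0)$ and these solid tori.

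The core of $T'$ has infinite order in $\pi_1(M)$. So the kernel of $\pi_1(\partial T')\to\pi_1(M)$ is generated by the meridian of $T'$. The image of the meridian of $T$ is a primitive element of this kernel. Therefore $h|_{N^0}$ extends to a homeomorphism $N\to M$. This homeomorphism induces $f_*$, and Mostow rigidity finishes the proof. \qed

For example, a chain $M_0\to M_1\to\dots\to M_n$ of degree one maps between closed hyperbolic 3-manifolds, none of which is a homotopy equivalence, has $n<\vol(M_0)/\Delta_0$.

\medskip
{\bf Proof of Theorem \ref{infinite}.} We may assume that $\epsilon<r/4$. By Brooks' theorem \cite{Bro} (see also \cite[Theorem 1.6]{FPS2}) and Dehn filling, $M$ is a geometric limit of closed hyperbolic manifolds $M_n$. For large $n$, the link $\cC$ corresponds to a geodesic link $\cC_n\subset M_n$ of length at most $2L$ and tube radius at least $r/2$.

Apply Theorem \ref{drill} to $M_n$ twice.
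\begin{itemize}
\item With $\epsilon/2$, it gives maps $f_n$ whose constant $K_0$ depends only on $r$, $L$ and $\epsilon$.
\item With a number much smaller than $r$ and than the injectivity radius of $M$, it gives maps $f_n'$ whose constant may depend on $M$ but not on $n$.
\end{itemize}
Along a subsequence, the maps $f_n'$ converge to a bi-Lipschitz embedding $f'$ of $M\setminus U_r(\cC)$ in a geometric limit $M'$ of the manifolds $\hat M_n$.

The image of $f'$ is closed. Its boundary tori are incompressible, so they cut off rank two cusps. Hence $M'$ is homeomorphic to $M\setminus\cC$, and its other ends are bi-Lipschitz to the ends of $M$. It follows that $M'$ is bi-Lipschitz to $\hat M$, with some constant. So $M'$ is a quasiconformal deformation of $\hat M$.

Fix two noncommuting loops in $M^{\ge\epsilon}$, based at a point $x$. Their holonomies converge to generators of a nonelementary group, and they move both $\tilde f_n(\tilde x)$ and $\tilde f_n'(\tilde x)$ a bounded distance. So these two points stay a bounded distance apart. The maps $f_n$ therefore subconverge to a $K_0$-bi-Lipschitz embedding $f:M^{\ge\epsilon}\to M'$ homotopic to $f'$.

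The set $M^{\ge\epsilon}$ contains a neighborhood of each end of $M$, and $f$ is quasiconformal there, with dilatation bounded in terms of $K_0$. By the reflection principle \cite[\S35]{Va}, it extends to a quasiconformal map between the conformal boundaries, with dilatation again bounded in terms of $K_0$.

The conformal boundary of $M$ is that of $\hat M$. So $M'$ and $\hat M$ are quasiconformally conjugate with controlled dilatation. By \cite[Theorem 2.5]{Mc}, there is a bi-Lipschitz diffeomorphism $M'\to\hat M$ whose constant depends only on $K_0$. Its composition with $f$ is the required embedding. \qed

\end{document}
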